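\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{remark}[lem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\M}{\mathbb M}
\newcommand{\K}{\mathbf K}\newcommand{\bs}{\backslash}\newcommand{\wX}{\widetilde X}
\newcommand{\af}{\mathfrak a}\newcommand{\gf}{\mathfrak g}\newcommand{\kf}{\mathfrak k}
\newcommand{\pf}{\mathfrak p}\newcommand{\uf}{\mathfrak u}
\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\un}{\mathrm{unip}}\newcommand{\eps}{\varepsilon}
\newcommand{\Treg}{\operatorname{Tr}_{\mathrm{reg}}}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\tr}{tr}
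\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title[Approximation of $L^2$-analytic torsion]{Approximation of $L^2$-analytic torsion for finite coverings of arithmetic locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Matz and M\"uller proved that, for strongly acyclic flat bundles, the regularized analytic torsion of the principal congruence quotients of $\SL(n,\R)/\SO(n)$ approximates the $L^2$-torsion. We prove this for every reductive group over $\Q$ and every Benjamini--Schramm convergent sequence of neat subgroups of an arithmetic group, congruence or not. This settles a conjecture of Matz and M\"uller. For congruence subgroups we obtain power saving error terms. For principal congruence subgroups of $\SL(3,\Z)$ and bundles with a large spectral gap we find the second term of the asymptotic expansion.
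\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The analytic torsion of Ray and Singer is a weighted product of the determinants of the Laplace operators on forms with values in a flat bundle. Bergeron and Venkatesh \cite{BV} used it to detect torsion in the cohomology of cocompact arithmetic groups. Their analytic input is the formula
\begin{equation}\label{limit}
\lim_{i\to\infty}\frac{\log T_{X_i}(\tau)}{\vol(X_i)}=t^{(2)}_{\wX}(\tau).
\end{equation}
Here the $X_i$ are compact quotients of a symmetric space $\wX$ whose injectivity radii tend to infinity, $\tau$ is a strongly acyclic representation, and $t^{(2)}_{\wX}(\tau)$ is the logarithm of the $L^2$-torsion per unit volume. By \cite{ABB}, for coverings of a fixed compact manifold it suffices that the injectivity radius is large at most points. The purpose of this paper is to prove the same statement for non-compact arithmetic quotients.

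Let $G$ be a connected reductive group over $\Q$, let $K_\infty$ be a maximal compact subgroup of $G_\infty=G(\R)^1$, and put $\wX=G_\infty/K_\infty$ and $d=\dim\wX$. Let $\tau$ be an irreducible finite dimensional representation of $G_\infty$ with an admissible inner product. It is strongly acyclic if $\tau\not\cong\tau_\theta$, where $\theta$ is the Cartan involution. (If $G_\infty$ is disconnected, we read this condition on the Lie algebra.) Let $\Gamma\subset G(\Q)$ be a neat arithmetic subgroup, $X=\Gamma\bs\wX$, and let $\Delta_p(\tau)$ be the Laplace operator on $p$-forms on $X$ twisted by $\tau$. For congruence subgroups, Matz and M\"uller \cite{MzM1,MzM3} defined a regularized trace $\Treg(e^{-t\Delta_p(\tau)})$ by inserting the heat kernel into Arthur's trace formula. They put
\begin{equation}\label{deftor}
\log T_X(\tau)=\frac12\sum_{p=0}^d(-1)^pp\,\FP_{s=0}\left(\frac1{s\Gamma(s)}\int_0^\infty\Treg\big(e^{-t\Delta_p(\tau)}\big)t^{s-1}dt\right),
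\end{equation}
where $\FP$ is the constant term of the Laurent expansion. We shall see that this definition extends to non-congruence subgroups. It depends on a choice of height functions on $\wX$, and we use the same ones for all $\Gamma$.

The following cases of \eqref{limit} are known for non-compact quotients. Hyperbolic manifolds were treated by Raimbault \cite{Ra} and M\"uller--Pfaff \cite{MP2} under additional hypotheses on the cusps. The main theorem of \cite{MzM2} covers the principal congruence subgroups of $\SL(n,\Z)$. For general $G$, the formula is conjectured in \cite[Conjecture 1.4]{MzM3}. It is proved there if $G$ satisfies the properties (TWN) and (BD) of \cite{FLM} and the levels involve a fixed finite set of primes, and without restriction on the levels for $\SL(3)$. Berland \cite{Be1,Be2} obtained an error term $O(N^{-k}(\log N)^a)$ for principal congruence subgroups of level $N$ when the spectral gap of $\tau$ is large. For $\SL(n)$ this is unconditional, with $k=n-1$. In general he assumes (TWN), (BD), and either a fixed set of primes or a conjectural bound for Arthur's global coefficients.

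We remove these hypotheses, and the congruence condition as well. Let $\eta_X(R)$ be the proportion of the volume of $X$ at which the injectivity radius is at most $R/2$. A sequence $X_i$ converges to $\wX$ in the sense of Benjamini--Schramm if $\eta_{X_i}(R)\to0$ for every $R$.

\begin{theo}\label{main}
Let $\Gamma_0\subset G(\Q)$ be an arithmetic subgroup and let $\tau$ be strongly acyclic. There exist $C,c,\vartheta>0$ such that for all neat subgroups $\Gamma\subset\Gamma_0$ of finite index and all $R\ge1$, the manifold $X=\Gamma\bs\wX$ satisfies
\[
\left|\frac{\log T_X(\tau)}{\vol(X)}-t^{(2)}_{\wX}(\tau)\right|\le C\left(e^{cR}\eta_X(R)+e^{-R}\right)^{\vartheta}.
\]
In particular, \eqref{limit} holds for every sequence of such manifolds which converges to $\wX$ in the sense of Benjamini--Schramm.
\end{theo}

For an open compact subgroup $K_f\subset G(\A_f)$ let $X(K_f)=G(\Q)\bs(\wX\times G(\A_f))/K_f$. The next statement contains \cite[Conjecture 1.4]{MzM3}, which is the case $K_i\to1$.

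\begin{cor}\label{conj}
Let $\tau$ be strongly acyclic. Let $K_i$ be open subgroups of a fixed open compact subgroup of $G(\A_f)$ whose projections to $G(\Q_p)$ shrink to $1$ for some prime $p$. Then \eqref{limit} holds for $X_i=X(K_i)$.
\end{cor}

Let $\K(N)\subset G(\A_f)$ be the principal congruence subgroup of level $N\ge3$, and let $\ell$ be the semisimple $\Q$-rank of $G$. If $\ell\ge1$, let $2d_{\min}$ be the least dimension of the conjugacy class of a unipotent element $\ne1$ of $G(\Q)$. The term $\lambda$-strongly acyclic refers to a spectral gap $\lambda$; see section \ref{sec-heat}.

\begin{theo}\label{cong}
\begin{enumerate}
\item Let $G$ be simply connected and $\Q$-simple with $G(\R)$ non-compact, and let $\tau$ be strongly acyclic. There exists $\kappa>0$ such that for all neat congruence subgroups $\Gamma\subset\Gamma_0$,
\[
\log T_X(\tau)=\vol(X)\,t^{(2)}_{\wX}(\tau)+O\big(\vol(X)^{1-\kappa}\big).
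\]
\item Let $G$ be reductive with $\ell\ge1$. There exists $\lambda_0>0$ such that for all $\lambda_0$-strongly acyclic $\tau$,
\[
\frac{\log T_{X(\K(N))}(\tau)}{\vol(X(\K(N)))}=t^{(2)}_{\wX}(\tau)+O_\tau\big(N^{-d_{\min}}(\log N)^\ell\big).
\]
\end{enumerate}
\end{theo}

Finally we return to the setting of \cite{MzM2}. Let $\wX_n=\SL(n,\R)/\SO(n)$ and $X_n(N)=\Gamma(N)\bs\wX_n$.

\begin{theo}\label{sln}
Let $\Gamma$ run over the neat subgroups of finite index of $\SL(n,\Z)$, and let $X=\Gamma\bs\wX_n$.
\begin{enumerate}
\item If $n=3,4$ and $\tau\not\cong\tau_\theta$, then $\log T_X(\tau)=\vol(X)t^{(2)}_{\wX_n}(\tau)+O(\vol(X)^{1-\kappa})$ for some $\kappa>0$.
\item If $n\ge5$, then $\sum_p(-1)^pp\Treg(e^{-t\Delta_p(\tau)})=0$ for every $\tau$ and $t$. Thus $T_X(\tau)=1$, the sum in \eqref{deftor} being taken under the integral.
\item If $n=3$ and $\tau$ is $\lambda_0$-strongly acyclic, there are constants $A(\tau)\ne0$ and $B(\tau)$ such that
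\[
\frac{\log T_{X_3(N)}(\tau)}{\vol(X_3(N))}=t^{(2)}_{\wX_3}(\tau)+\frac{A(\tau)\log N+B(\tau)}{N^2}+O\left(\frac{(\log N)^2}{N^3}\right).
\]
\end{enumerate}
\end{theo}

Parts (1) and (2) confirm the expectation of \cite[Remark 1.4]{MzM2}. Part (2) answers the question in \cite[Remark 1.3]{MzM2}; it only requires noticing that the cancellation of Moscovici and Stanton \cite{MS} takes place pointwise. Part (3) shows that the exponent $d_{\min}$ in Theorem \ref{cong} is optimal for $\SL(3)$.

\begin{remark}
Apart from Theorem \ref{sln}(2), we prove nothing for representations which are not strongly acyclic. For trivial coefficients, \eqref{limit} is to our knowledge open even for compact congruence hyperbolic $3$-manifolds. We also do not know whether the large gap is needed in Theorems \ref{cong}(2) and \ref{sln}(3).
\end{remark}

We now describe the method. The earlier proofs in higher rank estimate the fine spectral and geometric expansions term by term. The proof of Theorem \ref{main} uses neither expansion. It has three steps.

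First we show that Arthur's distribution, divided by the volume, is approximated by the mean value of the kernel over a truncated domain, with an error which is \emph{independent of $\Gamma$}. Such approximations are due to Arthur \cite{Ar3} and Finis--Lapid \cite{FL1}, where the error grows polynomially with the level. The uniformity comes from a dichotomy. If $\Gamma$ meets a unipotent radical in a subgroup of small index, the sum over this subgroup is close to an integral. If the index is large, the sum and the integral are both small.

Second, Arthur's distribution is a polynomial in the truncation parameter, and so it is recovered from truncated integrals by interpolation. This device is used for the geometric side in \cite{Ar3,FLM,FL3}. We use it for large time, where the spectral gap bounds the truncated integrals directly. This replaces (TWN) and (BD).

Third, the unipotent contributions of all the groups $\Gamma$ lie in a single finite dimensional space of distributions, which is stable under dilations. The proof is a soft version of Arthur's induction in \cite[\S8]{Ar3}. The finite part in \eqref{deftor} is a linear form on this space, hence continuous. This replaces the bounds for the global coefficients.

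Sections \ref{sec-prel} and \ref{sec-heat} contain notation and estimates for heat kernels. The first step is carried out in section \ref{sec-trunc}, and section \ref{sec-reg} defines the regularized trace. Sections \ref{sec-large} and \ref{sec-unip} contain the second and third steps. Theorem \ref{main} is proved in section \ref{sec-main}, and the other results in sections \ref{sec-cong} and \ref{sec-sln}.

\section{Preliminaries}\label{sec-prel}

All parabolic subgroups are defined over $\Q$. Fix a minimal one, $P_0=M_0U_0$, and a maximal compact subgroup $\K=K_\infty\K_f$ of $G(\A)$ which is admissible relative to $M_0$. We write $U_P$ for the unipotent radical of $P$. For standard parabolic subgroups we use the notation $\Delta_0^P$, $\rho_P$, $H_P$, $\tau_P^Q$, $\hat\tau_P^Q$, $F^P$ of \cite{Ar4}, except that $\af_P$ stands for Arthur's $\af_P^G$. Thus $\dim\af_0=\ell$. Functions on $G_\infty$ are identified with functions on $G(\R)/A_G(\R)^0$.

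Let $\gf=\kf\oplus\pf$ be the Lie algebra of $G_\infty$. Fix an invariant form $\mathcal B$ on $\gf$ which is positive on $\pf$ and negative on $\kf$. The norm $\|Y\|^2=-\mathcal B(Y,\theta Y)$ defines left invariant metrics on $G_\infty$ and $\wX$. We give $K_\infty$ volume one. Put $r(z)=\operatorname{dist}(zK_\infty,K_\infty)$ and $B_R=\{z\in G_\infty: r(z)\le R\}$. For $h\in C^\infty(G_\infty)$ and $b\ge0$ let
\[
\|h\|_b=\sup_z e^{br(z)}\big(|h(z)|+|\nabla h(z)|\big),\qquad \|h\|=\|h\|_0 .
\]
If a function $\phi$ on $G_\infty$ is left invariant under an arithmetic subgroup $\Gamma'$, we denote by $\M(\phi)$ its mean value over $\Gamma'\bs G_\infty$. It does not depend on $\Gamma'$.

The height functions are determined by an element $g\in G(\A_f)$, which we fix. For $\SL(n)$ we take $g=1$. If $P=\delta^{-1}P^s\delta$ with $P^s$ standard and $\delta\in G(\Q)$, put
\[
H_P(x)=H_{P^s}(\delta xg),\qquad F^P(x,T)=F^{P^s}(\delta xg,T),\qquad x\in G_\infty,
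\]
and let $\af_P$, $\Delta_0^P$, $\hat\tau_P$, etc.\ be those of $P^s$. For $\gamma\in G(\Q)$ these functions do not change when $(P,x,g)$ is replaced by $(\gamma P\gamma^{-1},\gamma_\infty x,\gamma_fg)$. In particular they are equivariant for $\Gamma_g=G(\Q)\cap g\K_fg^{-1}$.

Throughout, $\Gamma$ is a subgroup of finite index of $\Gamma_0$. The letters $C,c,\kappa$ denote positive constants which may change from line to line. They may depend on $G$, $\Gamma_0$, $g$ and the choices above, but \emph{never on $\Gamma$}. The constants $c$ do not depend on $\tau$.

We recall some reduction theory \cite{Bo}. The group $\Gamma_0\cap\Gamma_g$ has finitely many orbits on the set of minimal parabolic subgroups $P_*$, and it meets $U_0(\R)M_0(\R)^1$ in a cocompact lattice. So in proving an estimate for all triples $(\Gamma,P_*,x)$ we may replace $(\Gamma_0,g)$ by one of finitely many conjugates and assume that
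\begin{equation}\label{red}
P_*=P_0,\qquad x\in\omega e^HK_\infty,\qquad H=H_{P_*}(x)+O(1),
\end{equation}
where $\omega\subset U_0(\R)M_0(\R)^1$ is a fixed compact set. We call $H\in\af_0$ \emph{$Q$-reduced} if $\alpha(H)\ge-c_0$ for all $\alpha\in\Delta_0^Q$, where $c_0$ is a sufficiently large fixed constant. If $H$ in \eqref{red} is $G$-reduced, then $x=e^Hy$ with $y$ in a fixed compact set. The same two facts give, by unfolding,
\begin{equation}\label{unfold}
\M\Big(\sum_{P_*}e^{2\rho_0(H_{P_*}(x))}\phi(H_{P_*}(x))\Big)=C\int_{\af_0}\phi(H)\,dH,\qquad\phi\ge0.
\end{equation}
Put $n_\Gamma(x,R)=\#\{\gamma\in\Gamma: x^{-1}\gamma x\in B_R\}$.

\begin{lem}\label{count}
If $H=H_{P_*}(x)$ is $G$-reduced, then $n_{\Gamma_0}(x,R)\le Ce^{cR+2\rho_0(H)}$.
\end{lem}
\begin{proof}
We may assume $P_*=P_0$ and $x=a=e^H$. Since $B_R$ is covered by $Ce^{cR}$ left translates of $B_1$, it suffices to treat $R=2$. Let $\Lambda=\Gamma_0\cap U_0$. There is a Siegel set $\mathfrak S$, independent of $a$, with $a\in\mathfrak S$ and $aB_2\subset\Lambda\mathfrak S$. By the Siegel property, the $\gamma\in\Gamma_0$ with $\gamma a\in aB_2$ lie in a bounded number of cosets $\Lambda\gamma_i$. Two elements of one coset differ by some $\nu\in\Lambda$ with $a^{-1}\nu a\in B_4$. A bounded fundamental domain for $\Lambda$ stays bounded under conjugation by $a^{-1}$, and its volume is multiplied by $e^{-2\rho_0(H)}$. Hence there are $O(e^{2\rho_0(H)})$ such $\nu$.
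\end{proof}

\section{Heat kernels}\label{sec-heat}

Let $\Omega$ be the Casimir element and let $\nu_p$ be the representation of $K_\infty$ on $\Lambda^p\pf^*\otimes V_\tau$. By Kuga's lemma, $\Delta_p(\tau)$ is the operator $\tau(\Omega)-\Omega$ on $(C^\infty(\Gamma\bs G_\infty)\otimes\nu_p)^{K_\infty}$. Following \cite{Be1}, we call $\tau$ \emph{$\lambda$-strongly acyclic} if $\tau(\Omega)-\pi(\Omega)\ge\lambda$ for all irreducible unitary $\pi$ such that $(\pi\otimes\nu_p)^{K_\infty}\neq0$ for some $p$. Then $\Delta_p(\tau)\ge\lambda$ on $\wX$ and on all its quotients. We call $\tau$ strongly acyclic if this holds for some $\lambda>0$. By the proof of \cite[Lemma 4.1]{BV}, this is so if $\tau\not\cong\tau_\theta$. (The group is semisimple there. A centre $\mathfrak z$ adds to $\tau(\Omega)-\pi(\Omega)$ a term which is at least $\|\tau|_{\mathfrak z\cap\pf}\|^2$.) If $G$ is semisimple and $\rk G>\rk K_\infty$, there are infinitely many $\lambda$-strongly acyclic representations for each $\lambda$ \cite[Proposition 3.2]{Be1}.

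Fix $p$ and a $\lambda$-strongly acyclic $\tau$, and write $\Delta=\Delta_p(\tau)$. For an even Schwartz function $f$ on $\R$, the operator $f(\sqrt\Delta)$ on $\wX$ is convolution with a smooth matrix valued function on $G_\infty$. Let $h_f$ be its pointwise trace. Fix an integer $m>d/4+1$ and put
\[
|f|_\lambda=\sup_{\xi^2\ge\lambda}(1+\xi^2)^{2m}|f(\xi)|.
\]

\begin{lem}\label{sob}
We have $\|h_f\|\le C|f|_\lambda$. If $\hat f$ is supported in $[-R,R]$, then $h_f$ is supported in $B_R$, and for torsion free $\Gamma$,
\[
\Big|\sum_{\gamma\in\Gamma}h_f(x^{-1}\gamma x)\Big|\le C\,n_\Gamma(x,2)\,|f|_\lambda .
\]
\end{lem}
\begin{proof}
The unit ball around $xK_\infty$ maps to $\Gamma\bs\wX$ with multiplicity at most $n_\Gamma(x,2)$. Let $E_x$ send a square integrable form $\phi$ on $\Gamma\bs\wX$ to the $1$-jet of $(1+\Delta)^{-m}\phi$ at $x$. The elliptic estimate on the ball gives $\|E_x\|^2\le Cn_\Gamma(x,2)$. The kernel of $f(\sqrt\Delta)$ at $(x,y)$ and its first derivatives are entries of $E_x(1+\Delta)^{2m}f(\sqrt\Delta)E_y^*$, which has norm at most $\|E_x\|\|E_y\||f|_\lambda$. The same argument on $\wX$ gives the first claim. The statement on the support is finite propagation speed \cite{CGT}. It also shows that the sum over $\Gamma$ is the trace of the kernel on $\Gamma\bs\wX$ at $(x,x)$.
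\end{proof}

Let $f_t(\xi)=e^{-t\xi^2}$, so that $h_t=h_t^{\tau,p}:=h_{f_t}$ is the trace of the heat kernel. Fix an even $\chi\in C_c^\infty((-1,1))$ which equals $1$ on $[-\frac12,\frac12]$, and put
\[
f_{t,R}(\xi)=\frac1{\sqrt{4\pi t}}\int_\R\chi(u/R)e^{-u^2/4t}\cos(u\xi)\,du,\qquad h_{t,R}=h_{f_{t,R}}.
\]
The support of $h_{t,R}$ lies in the interior of $B_R$.

\begin{lem}\label{heat}
Fix $\eps>0$ and $b\ge0$. For $t>0$ and $R\ge\eps$,
\begin{equation}\label{tail}
|f_t-f_{t,R}|_\lambda\le Ce^{-R^2/20t},\qquad \|h_t-h_{t,R}\|_b\le Ce^{10b^2t-R^2/40t}.
\end{equation}
For $t\ge1$ we have $|f_t|_\lambda\le Ce^{-\lambda t}$ and $\|h_t\|_b\le Ce^{(10b^2-\lambda/2)t}$.
\end{lem}
\begin{proof}
The function $(1-\chi(u/R))t^{-1/2}e^{-u^2/4t}$ is supported in $|u|\ge R/2$. Its $i$-th derivative has $L^1$-norm $O((1+t^{-i/2})e^{-R^2/18t})$. This gives the first bound. Apply it with $\max(R,r(z))$ in place of $R$. By Lemma \ref{sob}, the function $h_t-h_{t,R}$ and its gradient are $O(e^{-\max(R,r(z))^2/20t})$ at $z$. Since $br-r^2/40t\le10b^2t$, the second bound follows.

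Let $t\ge1$. The bound for $f_t$ is clear. Thus $h_t$ and its gradient at $z$ are both $O(e^{-\lambda t})$ and $O(e^{-r(z)^2/20t})$. The geometric mean of these bounds gives the last claim.
\end{proof}

\section{Uniform bounds for the truncated kernel}\label{sec-trunc}

In this section $\Gamma$ need not be neat, $R\ge1$, and $h\in C^\infty(G_\infty)$ is supported in $B_R$. For a parabolic subgroup $P$ let $U=U_P$, $\Gamma_U=\Gamma\cap U$, and
\begin{equation}\label{kP}
\begin{split}
k_P(x)=k_{P,\Gamma}(h,x)&=\frac1{\vol(\Gamma_U\bs U(\R))}\int_{\Gamma_U\bs U(\R)}\sum_{\gamma\in\Gamma\cap P}h(x^{-1}\gamma ux)\,du\\
&=\frac1{\vol(\Gamma_U\bs U(\R))}\sum_{\gamma\in(\Gamma\cap P)/\Gamma_U}\int_{U(\R)}h(x^{-1}\gamma ux)\,du.
\end{split}
\end{equation}
For $T\in\af_0$, Arthur's truncated kernel is
\[
k^T(x)=\sum_P(-1)^{\dim\af_P}\hat\tau_P(H_P(x)-T)k_P(x).
\]
The sum runs over all parabolic subgroups and is finite for each $x$ \cite[Lemma 5.1]{Ar1}. The function $k^T$ is invariant under $\Gamma\cap\Gamma_g$. Restricting the sums in \eqref{kP} to unipotent $\gamma$ gives the unipotent kernels. \emph{All statements of this section hold for the unipotent kernels too, with the same proofs.}

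Let $Q=MU$ be standard and $P\subset Q$. Let $\Gamma_M$ be the image of $\Gamma\cap Q$ in $M$, which is an arithmetic group. Write $x=ue^Hmk$ with $u\in U(\R)$, $H\in\af_Q$, $m\in M(\R)^1$ and $k\in K_\infty$. The second line of \eqref{kP} gives
\begin{equation}\label{descent}
k_{P,\Gamma}(h,x)=\frac{e^{2\rho_Q(H)}}{\vol(\Gamma_U\bs U(\R))}\,k_{P\cap M,\Gamma_M}(h_k,m),\qquad h_k(m)=\int_{U(\R)}h(k^{-1}umk)\,du.
\end{equation}
The function $h_k$ on $M(\R)^1$ is supported in $B_{cR}$, and $\|h_k\|\le Ce^{cR}\|h\|$.

\begin{lem}\label{key}
Let $P_*\subset P\subset Q$ with $P_*$ minimal and $\Delta_0^Q=\Delta_0^P\sqcup\{\alpha\}$. If $H=H_{P_*}(x)$ is $Q$-reduced, then
\[
|k_P(x)-k_Q(x)|\le Ce^{cR}\|h\|\,e^{2\rho_0(H)-\alpha(H)}.
\]
\end{lem}
\begin{proof}
Assume \eqref{red}. The volume in \eqref{descent} is at least the corresponding volume for $\Gamma_0$, and $\Gamma_M\subset(\Gamma_0)_M$. So \eqref{descent} reduces the lemma to the case $Q=G$. After conjugating $h$ by a bounded element we may assume $x=a=e^H$. Put
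\[
U=U_P,\quad\Lambda=\Gamma\cap U,\quad\Lambda_0=\Gamma_0\cap U,\quad\iota=[\Lambda_0:\Lambda],\quad L=e^{\alpha(H)},
\]
and $n_0=n_{\Gamma_0}(a,R+C_1)$ with a sufficiently large constant $C_1$. By Lemma \ref{count} it suffices to prove
\begin{equation}\label{goal}
|k_P(a)-k_G(a)|\le Ce^{cR}L^{-1}n_0\|h\|.
\end{equation}

Let $|u|$ be the distance from $u$ to $1$ in a left invariant metric on $U(\R)$. Every root of $U$ contains $\alpha$, so $\Ad(a^{-1})$ has norm at most $C/L$ on the Lie algebra $\uf$ of $U$. Therefore
\begin{equation}\label{contract}
a^{-1}ua\ \text{ is joined to $1$ by a path of length at most }C|u|/L.
\end{equation}
Fix a bounded fundamental domain $\mathcal F_0$ for $\Lambda_0\bs U(\R)$. The second line of \eqref{kP}, and then the first line with \eqref{contract}, give
\begin{equation}\label{triv}
|k_P(a)|\le\iota^{-1}k_{P,\Gamma_0}(|h|,a)\le\iota^{-1}n_0\|h\|.
\end{equation}
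Also $|k_G(a)|\le n_\Gamma(a,R)\|h\|$. So we may assume $L\ge e^{c_1R}$, where $c_1$ is as large as we please.

We claim that then every $\gamma\in\Gamma_0$ with $a^{-1}\gamma a\in B_R$ lies in $P$. Let $w$ be a rational vector spanning the line $\Lambda^{\dim U}\uf$ in the exterior algebra of $\operatorname{Lie}G$. The stabilizer of this line is $P$. The representation generated by $w$ is the sum of this line and of weight spaces whose weights are obtained from that of $w$ by subtracting at least one root of $U$. If $\gamma\notin P$, then $\gamma w$ has a non-zero component in one of these spaces. Its norm is bounded below, because $\Gamma_0w$ has bounded denominators. Hence $L\le C\|a^{-1}\gamma aw\|\le Ce^{cR}$, a contradiction.

Fix a finite symmetric generating set of $\Lambda_0$ and put $l=\min(\iota,\lfloor L\rfloor)$. The Schreier graph of $\Lambda\bs\Lambda_0$ is connected. So there are $\nu_1,\dots,\nu_l\in\Lambda_0$ of word length less than $l$ such that the cosets $\Lambda\nu_i$ are distinct. Then the cosets $\Gamma\nu_i$ are disjoint, and $a^{-1}\nu_ia$ is bounded by \eqref{contract}. Thus
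\begin{equation}\label{cosets}
l\cdot n_\Gamma(a,R')\le n_{\Gamma_0}(a,R'+C)\quad\text{for all }R'.
\end{equation}

If $\iota>L$, then \eqref{triv} and \eqref{cosets} show that $k_P(a)$ and $k_G(a)$ are both $O(L^{-1}n_0\|h\|)$. If $\iota\le L$, then $\mathcal F=\bigcup_i\nu_i\mathcal F_0$ is a fundamental domain for $\Lambda\bs U(\R)$ on which $|u|\le C\iota$. By the claim,
\[
k_P(a)-k_G(a)=\frac1{\vol\mathcal F}\int_{\mathcal F}\sum_{\gamma\in\Gamma\cap P}\big(h(a^{-1}\gamma a\cdot a^{-1}ua)-h(a^{-1}\gamma a)\big)du.
\]
By \eqref{contract} each term is $O(\iota L^{-1}\|h\|)$. By \eqref{cosets} the number of non-zero terms is at most $n_\Gamma(a,R+C)\le n_0/\iota$. This proves \eqref{goal}.
\end{proof}

We call $T$ \emph{regular} if $m(T)=\min_{\alpha\in\Delta_0}\alpha(T)$ is positive and so large that Arthur's partition lemma \cite[Lemma 6.4]{Ar1} holds for $G$ and its standard Levi subgroups. This condition does not involve $\Gamma$ or $h$.

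\begin{prop}\label{trunc}
For regular $T$ put $E(T)=(1+\|T\|)^\ell e^{-m(T)}$. Then
\[
\M\big(|k^T-F^G(\cdot,T)k_G|\big)\le Ce^{cR}\|h\|E(T),\qquad\M\big(1-F^G(\cdot,T)\big)\le CE(T).
\]
\end{prop}
\begin{proof}
The combinatorial identities of \cite[\S\S6--7]{Ar1} (see also \cite[\S8]{Ar4}) give
\begin{multline}\label{sigma}
k^T(x)-F^G(x,T)k_G(x)\\=\sum_{P_1\subsetneq P_2}F^{P_1}(x,T)\,\sigma_{P_1}^{P_2}(H_{P_1}(x)-T)\sum_{P_1\subset P\subset P_2}(-1)^{\dim\af_P}k_P(x),
\end{multline}
where $\sigma_{P_1}^{P_2}$ is the characteristic function of a cone in $\af_{P_1}$. Put $I=\Delta_0^{P_2}\setminus\Delta_0^{P_1}$. By \cite[Lemma 6.1, Corollary 6.2]{Ar1}, every $Y$ in this cone satisfies $\alpha(Y)>0$ for $\alpha\in I$, and $\max_{\alpha\in I}\alpha(Y)\ge\kappa\|Y\|$.

Suppose that the pair $(P_1,P_2)$ contributes at $x$. By the definition of $F^{P_1}$ there is a minimal $P_*\subset P_1$ such that $H=H_{P_*}(x)$ is $P_1$-reduced and the projection of $H-T$ to $\af_0^{P_1}$ is a non-positive combination of simple coroots. Let $Y$ be the projection of $H-T$ to $\af_{P_1}$. It follows that the projection of $H$ to $\af_0^{P_1}$ is $O(1+\|T\|)$, and that $\alpha(H)\ge\alpha(T)+\alpha(Y)$ for $\alpha\in I$. In particular $H$ is $P_2$-reduced.

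Choose $\alpha\in I$ with $\alpha(Y)\ge\kappa\|Y\|$, and group the terms of the inner sum in \eqref{sigma} into pairs which differ by $\alpha$. By Lemma \ref{key} the absolute value of this sum is at most
\[
Ce^{cR}\|h\|\,e^{2\rho_0(H)}e^{-m(T)-\kappa\|Y\|}.
\]
The pair $(P_1,P_2)$ is determined by its type and by $P_*$. So the first bound follows from \eqref{unfold}.

For the second bound, the partition lemma gives $1-F^G=\sum_{P_1\ne G}F^{P_1}\sigma_{P_1}^G$, with the arguments as in \eqref{sigma}. Here $H$ is $G$-reduced, so $1\le Ce^{2\rho_0(H)-\alpha(H)}$, and the same majorant applies.
\end{proof}

If $F^G(x,T)=1$, then some $H_{P_*}(x)$ is $G$-reduced and $O(1+\|T\|)$. So Lemma \ref{count} and \eqref{unfold} give
\begin{equation}\label{mean}
\begin{split}
F^G(x,T)\,n_{\Gamma_0}(x,R)&\le Ce^{c(R+\|T\|)},\\
\M\big(F^G(\cdot,T)\,n_{\Gamma_0}(\cdot,R)\big)&\le Ce^{cR}(1+\|T\|)^\ell.
\end{split}
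\end{equation}
Hence for regular $T$,
\[
j^T_\Gamma(h)=j^T_{\Gamma,g}(h):=\M(k^T)
\]
is a distribution of order at most one. It is invariant under conjugation by $K_\infty$.

The next lemma is Arthur's \cite[\S\S2--3]{Ar2}. We indicate why no congruence condition is needed. By \cite[Lemmas 2.1, 2.2]{Ar2} there are functions $\Psi_Q(H,Z)$, depending only on the projections of $H$ and $Z$ to $\af_Q$ and compactly supported in $H\in\af_Q$, locally uniformly in $Z$, such that
\begin{equation}\label{Psi}
\hat\tau_P(H-Z)=\sum_{Q\supset P}(-1)^{\dim\af_Q}\hat\tau_P^Q(H)\Psi_Q(H,Z).
\end{equation}
Moreover $p_Q(Z)=\int_{\af_Q}\Psi_Q(H,Z)\,dH$ is a polynomial of degree $\dim\af_Q$. Let $H_Q^\infty$ be the height function for $g=1$, and put $h^y(z)=h(yzy^{-1})$.

\begin{lem}\label{var}
Let $T$ be regular. For each standard $Q\ne G$ there is a finite linear combination $D_Q$ of distributions $j^T_{\Gamma',g'}$ of the group $M_Q$ such that, for $y\in G_\infty$ and $T+S$ regular,
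\[
j_\Gamma^{T+S}(h^y)=j_\Gamma^T(h)+\sum_{Q\ne G}D_Q\Big(\int_{K_\infty}p_Q\big(S-H^\infty_Q(ky)\big)h_k\,dk\Big).
\]
\end{lem}
\begin{proof}
Replace $x$ by $xy$ in the mean value on the left, and apply \eqref{Psi}. We obtain the mean value of
\[
\sum_Q\Psi_Q\big(H_Q(x)-T,\,S-H_Q(xy)+H_Q(x)\big)\sum_{P\subset Q}(-1)^{\dim\af_P^Q}\hat\tau_P^Q(H_P(x)-T)k_P(x).
\]
The groups $Q$ fall into finitely many classes under $\Gamma_1=\Gamma\cap\Gamma_g$, and each class unfolds to an integral over $(\Gamma_1\cap Q)\bs G_\infty$. After conjugating $(\Gamma,g)$ by an element of $G(\Q)$ we may assume that $Q=MU$ is standard. Write $x=ue^Hmk$ as in \eqref{descent}, and $g\in U(\A_f)g'\K_f$ with $g'\in M(\A_f)$. Then $H_Q(xy)-H_Q(x)=H^\infty_Q(ky)$. By \eqref{descent} the inner sum is a constant times $e^{2\rho_Q(H)}$ times the truncated kernel for $(M,\Gamma_M,g',h_k)$ at $m$. This kernel is integrable by Proposition \ref{trunc}. The exponential cancels against the Haar measure, and the integral over $H$ gives $p_Q$.
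\end{proof}

Taking $y=1$, we see that $j_\Gamma^T(h)$ is a polynomial in $T$ of degree at most $\ell$. Let $j_\Gamma(h)$ be its value at Arthur's point $T_0$ \cite[Lemma 1.1]{Ar2}, and let $j_\Gamma^{\un}(h)$ be the unipotent analogue. Define $\rho^\vee\in\af_0$ by $\alpha(\rho^\vee)=1$ for $\alpha\in\Delta_0$. Put $F_v=F^G(\cdot,T_0+v\rho^\vee)$, and fix $v_0\ge1$ such that $T_0+v\rho^\vee$ is regular for $v\ge v_0$. The $(\ell+1)$-st difference of a polynomial of degree $\ell$ vanishes. So Proposition \ref{trunc} yields the following.

\begin{cor}\label{interp}
For $v\ge v_0$ we have, uniformly in $\Gamma$,
\[
j_\Gamma(h)=\sum_{i=1}^{\ell+1}(-1)^{i-1}\binom{\ell+1}{i}\M(F_{iv}k_G)+O\big(e^{cR-v/2}\|h\|\big).
\]
The same formula holds for $j_\Gamma(h)-h(1)$ if the term $\gamma=1$ is omitted from $k_G$.
\end{cor}

\section{The regularized trace}\label{sec-reg}

By Corollary \ref{interp} with $v=v_0$ and \eqref{mean}, there is a constant $c_2$ with $|j_\Gamma(h)|\le Ce^{c_2R}\|h\|$ for $h$ supported in $B_R$. Put $b_0=c_2+1$. Choose a partition of unity $(\psi_i)_{i\ge0}$ on $G_\infty$ such that $\psi_i$ is supported in $\{|r(z)-i|\le1\}$ and each left invariant derivative of $\psi_i$ is bounded independently of $i$. For $b\ge b_0$ and $R\geq 0$ we get
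\begin{equation}\label{far}
\sum_{i\ge R}|j_\Gamma(\psi_ih)|\le Ce^{-(b-c_2)R}\|h\|_b .
\end{equation}
We extend $j_\Gamma$ to functions with $\|h\|_b<\infty$ by $j_\Gamma(h)=\sum_ij_\Gamma(\psi_ih)$. The same applies to $j^{\un}_\Gamma$. If $\|\cdot\|_b^*$ denotes the dual norm, then $\|j_\Gamma\|^*_b$ and $\|j^{\un}_\Gamma\|_b^*$ are bounded independently of $\Gamma$. For neat $\Gamma$ and $X=\Gamma\bs\wX$ we define
\begin{equation}\label{regtr}
\Treg\big(e^{-t\Delta_p(\tau)}\big)=\vol(X)\,j_\Gamma(h_t^{\tau,p}).
\end{equation}

In \cite{MzM1,MzM2,MzM3} the regularized trace on $X(K_f)$ is $J_{\mathrm{geo}}(h_t^{\tau,p}\otimes\chi_{K_f})$. Here $J_{\mathrm{geo}}$ is the geometric side of the trace formula and $\chi_{K_f}=\mathbf 1_{K_f}/\vol(K_f)$. The next lemma shows that the definitions are compatible. For $\GL(n)$ it is a computation of Hoffmann \cite[\S11]{MzM2}.

\begin{lem}\label{adelic}
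Let $K_0\subset G(\A_f)$ be open and compact, and let $\Xi$ be a set of representatives of the finite set $G(\Q)\bs G(\A_f)/(K_0\cap\K_f)$. For neat open $K_f\subset K_0$, the number $J_{\mathrm{geo}}(h_t^{\tau,p}\otimes\chi_{K_f})/\vol(X(K_f))$ is a finite convex combination, with coefficients independent of $t$ and $p$, of the numbers $j_{\Gamma,g}(h_t^{\tau,p})$ with
\[
g\in\Xi,\qquad\Gamma=G(\Q)\cap gkK_fk^{-1}g^{-1},\qquad k\in K_0\cap\K_f .
\]
\end{lem}
\begin{proof}
First let $h$ have compact support, and put $f=h\otimes\chi_{K_f}$. Arthur's kernel for $P$ at the point $z=xgk$ is
\[
\int_{U_P(\Q)\bs U_P(\A)}\sum_{\gamma\in P(\Q)}f(z^{-1}\gamma uz)\,du .
\]
By strong approximation for $U_P$ this equals $k_{P,\Gamma}(h,x)/\vol(K_f)$. The heights for $gk$ are those for $g$. The adelic truncated kernel is right invariant under $K_f\cap\K_f$. Split its integral according to $G(\Q)\bs G(\A_f)/(K_f\cap\K_f)$. Since $\vol(X(K_f))=\vol(G(\Q)\bs G(\A)^1)/\vol(K_f)$, this gives the claim for $h$, first for regular $T$ and then for $T_0$.

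The partial sums of $\sum_i\psi_ih_t$ converge to $h_t$ in $L^1$ together with all derivatives, because $h_t$ lies in the $L^1$-Schwartz space \cite[\S3]{MzM2}. By \cite[Theorem 7.1]{FL1}, $J_{\mathrm{geo}}$ is continuous for this topology.
\end{proof}

\section{Large time behavior of the regularized trace}\label{sec-large}

\begin{prop}\label{large}
Let $\tau$ be $\lambda$-strongly acyclic. Then $|j_\Gamma(h_t)|\le Ct^\ell e^{-\lambda t}$ for all $t\ge1$ and all neat $\Gamma$.
\end{prop}
\begin{proof}
Put $R=(400b_0^2+40\lambda)^{1/2}t$. Lemma \ref{heat} gives
\[
\|h_t-h_{t,R}\|_{b_0}\le Ce^{-\lambda t},\qquad|f_{t,R}|_\lambda\le Ce^{-\lambda t}.
\]
By the first bound we may replace $h_t$ by $h_{t,R}$. By the second bound and Lemma \ref{sob},
\[
\|h_{t,R}\|\le Ce^{-\lambda t},\qquad|k_{G,\Gamma}(h_{t,R},x)|\le Ce^{-\lambda t}n_{\Gamma_0}(x,2).
\]
Apply Corollary \ref{interp} with $v=v_0+2cR$. The error term is $O(e^{-\lambda t})$, and the mean values are $O(v^\ell e^{-\lambda t})$ by \eqref{mean}.
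\end{proof}

\section{The unipotent contribution}\label{sec-unip}

Fix a faithful rational representation of $G$. The eigenvalues of an element of $B_R$ have absolute values between $e^{-cR}$ and $e^{cR}$.

\begin{lem}\label{neat}
There exists $\eps\in(0,1]$ such that $j_\Gamma(h)=j_\Gamma^{\un}(h)$ for all neat $\Gamma$ and all $h$ supported in $B_\eps$.
\end{lem}
\begin{proof}
In \eqref{kP} the element $x^{-1}\gamma ux$ has the same characteristic polynomial as $\gamma$, and this polynomial is integral. Only finitely many integral polynomials occur for elements of $B_1$. So if $\eps$ is small and $\gamma$ contributes, all eigenvalues of $\gamma$ have absolute value one. They are roots of unity by Kronecker's theorem, and they equal $1$ because $\Gamma$ is neat.
\end{proof}

Let $\cN\subset\gf$ be the nilpotent cone. The exponential map is a diffeomorphism from a neighborhood of $\cN$ onto a neighborhood of the set of unipotent elements. The distributions $j^{T,\un}_\Gamma$ and the Dirac distribution $\delta_1$ annihilate all functions which vanish on this set. So we may also regard them as distributions on $\gf$.

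For $\phi\in C_c^\infty(\gf)$, a standard parabolic subgroup $Q$, and $Y$ in the Lie algebra of $M_Q(\R)^1$, put
\[
\phi_{Q,y}(Y)=\int_{K_\infty}\int_{\uf_Q}p_Q\big(-H_Q^\infty(ky)\big)\,\phi\big(\Ad(k^{-1})(Y+Z)\big)\,dZ\,dk.
\]
We define a vector space $\cD(G)$ by induction on $\ell$. It consists of the distributions $D$ on $\gf$ of order at most one which annihilate all functions vanishing on $\cN$, and for which there exist $D_Q\in\cD(M_Q)$ with
\begin{equation}\label{defD}
D(\phi\circ\Ad y)-D(\phi)=\sum_{Q\ne G}D_Q(\phi_{Q,y})\qquad\text{for all }\phi\text{ and all }y\in G_\infty.
\end{equation}
For $s>0$ let $\phi_s(Y)=\phi(sY)$ and $D^s(\phi)=D(\phi_s)$.

\begin{prop}\label{finite}
The space $\cD(G)$ is finite dimensional and stable under $D\mapsto D^s$. It contains $\delta_1$ and the distributions $j^{T,\un}_{\Gamma,g}$ for all arithmetic $\Gamma$, all $g$ and all $T\in\af_0$.
\end{prop}
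\begin{proof}
We use induction on $\ell$. Consider the space of tuples $(D,(D_Q))$ as in the definition. The kernel of its projection to $\prod_Q\cD(M_Q)$ consists of invariant distributions of order at most one supported in $\cN$. These form a finite dimensional space, by Bruhat's argument. Namely, $\cN$ is a finite union of orbits, and we can filter it by closed invariant subsets which differ by one orbit at each step. On that orbit, the leading transversal symbol of an invariant distribution is an invariant generalized section of one of two homogeneous vector bundles of finite rank, according to the transversal order. Such a section is smooth and is determined by its value at one point. Hence $\dim\cD(G)<\infty$.

We have $(\phi_s)_{Q,y}=s^{-\dim U_Q}(\phi_{Q,y})_s$. So $D^s$ satisfies \eqref{defD} with $s^{-\dim U_Q}D_Q^s$ in place of $D_Q$.

If $Y$ is a nilpotent element of the Lie algebra of $M_Q$, then $\R Y+\uf_Q$ is a nilpotent Lie algebra. So $Z\mapsto\exp(Y+Z)\exp(-Y)$ is a measure preserving bijection $\uf_Q\to U_Q(\R)$. Therefore the unipotent version of Lemma \ref{var} with $S=0$ is the identity \eqref{defD} for $j_{\Gamma,g}^{T,\un}$, provided $T$ is regular. Since this distribution is polynomial in $T$, the last claim follows for all $T$.
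\end{proof}

\begin{lem}\label{expansion}
Let $D\in\cD(G)$. As $t\to0$, the function $D(h_{t,\eps})$ has an asymptotic expansion in the functions $t^{z+k/2}(\log t)^i$. Here $k=0,1,2,\dots$, while $z\in\C$ and $i\ge0$ run over finite sets.
\end{lem}
\begin{proof}
The dilations define a continuous representation of $\R_{>0}$ on $\cD(G)$. Hence
\begin{equation}\label{dil}
D^s=\sum_{z,i}s^z(\log s)^iD_{z,i},
\end{equation}
a finite sum with $D_{z,i}\in\cD(G)$. If $s\ge1$ and $\phi$ is supported in $\|Y\|\le s$, it follows that $|D(\phi)|=|D^{1/s}(\phi_s)|\le Cs^c\|\phi\|_{C^1}$. So the elements of $\cD(G)$ are tempered.

By \eqref{tail} and the local expansion of the heat kernel \cite[Theorem 2.30]{BGV}, there is an asymptotic expansion
\[
h_{t,\eps}\sim t^{-d/2}e^{-r^2/4t}\sum_{k\ge0}a_kt^k
\]
with respect to $\|\cdot\|$. The $a_k$ are smooth and can be chosen with support in any given neighborhood of $K_\infty$. As $D$ has order at most one, it suffices to treat $D(e^{-r^2/4t}a_k)$.

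The only unipotent element of $K_\infty$ is $1$. So on $\cN$ the function $a_k\circ\exp$ agrees with a smooth function $a$ supported in a small ball around $0$. Put $q(Y)=r(\exp Y)^2-\frac12\mathcal B(Y,Y)$. Then $q(Y)=r(\exp Y)^2$ on $\cN$. Since $r(\exp Y)^2=\|Y_\pf\|^2+O(\|Y\|^3)$, we have $q(Y)=\frac12\|Y\|^2+O(\|Y\|^3)$. We may therefore assume $q(Y)\ge\frac14\|Y\|^2$ on the support of $a$. With $\sigma=\sqrt t$ we obtain
\[
D(e^{-r^2/4t}a_k)=D^{1/\sigma}(\Phi_\sigma),\qquad\Phi_\sigma(Y)=e^{-q(\sigma Y)/4\sigma^2}a(\sigma Y).
\]
The map $\sigma\mapsto\Phi_\sigma$ extends to a smooth map from $[0,1]$ to the Schwartz space of $\gf$. Its Taylor expansion and \eqref{dil} give the result.
\end{proof}

\section{Proof of the main result}\label{sec-main}

For a linear form $D$ put
\[
\cT(D)=\frac12\sum_{p=0}^d(-1)^pp\,\FP_{s=0}\left(\frac1{s\Gamma(s)}\int_0^\infty D(h_t^{\tau,p})t^{s-1}dt\right)
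\]
whenever this makes sense. Then $t^{(2)}_{\wX}(\tau)=\cT(\delta_1)$ by definition. Let $\Gamma$ be neat. By \eqref{tail} and Lemmas \ref{neat} and \ref{expansion}, the function $j_\Gamma(h_t)$ has an asymptotic expansion as $t\to0$. By Proposition \ref{large} it decays exponentially as $t\to\infty$. So \eqref{deftor} is defined, and $\log T_X(\tau)=\vol(X)\cT(j_\Gamma)$.

\begin{prop}\label{holder}
Let $\tau$ be $\lambda$-strongly acyclic, $b\ge b_0$, $0<\vartheta\le1$ and $20b^2\vartheta<\lambda$. Then for all neat $\Gamma$,
\[
|\cT(j_\Gamma)-\cT(\delta_1)|\le C\big(\|j_\Gamma-\delta_1\|_b^*\big)^\vartheta .
\]
\end{prop}
\begin{proof}
Put $D=j_\Gamma-\delta_1$ and $\zeta=\|D\|_b^*$. Then $\zeta\le C$. The term of degree $p$ in $\cT(D)$ is a fixed multiple of
\begin{equation}\label{three}
\FP_{s=0}\left(\frac1{s\Gamma(s)}\int_0^1D(h_{t,\eps})t^{s-1}dt\right)+\int_0^1D(h_t-h_{t,\eps})\frac{dt}t+\int_1^\infty D(h_t)\frac{dt}t .
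\end{equation}
In the first term we may replace $D$ by $j_\Gamma^{\un}-\delta_1\in\cD(G)$, by Lemma \ref{neat}. By Lemma \ref{expansion} this term defines a linear form on $\cD(G)$. The form vanishes on the kernel of the seminorm
\[
D'\mapsto\sup\{|D'(h)|:\operatorname{supp}h\subset B_\eps,\ \|h\|_b\le1\}.
\]
Since $\cD(G)$ is finite dimensional, the form is bounded by a multiple of the seminorm. Using Lemma \ref{neat} again, we see that the first term is $O(\zeta)$. The second term is $O(\zeta)$ by \eqref{tail}. For $t\ge1$, Lemma \ref{heat} and Proposition \ref{large} give
\[
|D(h_t)|\le Ce^{-\lambda t/2}\min\big(1,\zeta e^{10b^2t}\big)\le C\zeta^\vartheta e^{(10b^2\vartheta-\lambda/2)t}.
\]
So the third term is $O(\zeta^\vartheta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $h$ be supported in $B_R$. The sum $\sum_{\gamma\in\Gamma\setminus\{1\}}h(x^{-1}\gamma x)$ is bounded by $n_{\Gamma_0}(x,R)\|h\|$, and it vanishes outside a set of relative measure $\eta_X(R)$. By Corollary \ref{interp} and the first bound in \eqref{mean},
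\[
|j_\Gamma(h)-h(1)|\le Ce^{cR}\big(e^{cv}\eta_X(R)+e^{-v/2}\big)\|h\|.
\]
Choose $v=v_0+2(c+1)R$. For general $h$ apply this to $\sum_{i\le R-1}\psi_ih$, and estimate the remaining part by \eqref{far}. With a larger $c$ we get
\[
\|j_\Gamma-\delta_1\|_{b_0}^*\le C\big(e^{cR}\eta_X(R)+e^{-R}\big).
\]
Proposition \ref{holder} now gives the inequality of the theorem. For a Benjamini--Schramm convergent sequence, let first $i\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Congruence subgroups}\label{sec-cong}

For $\gamma\in\Gamma_0$ let $\varphi_\Gamma(\gamma)$ be the proportion of cosets $\Gamma\delta\in\Gamma\bs\Gamma_0$ with $\delta\gamma\delta^{-1}\in\Gamma$. Integration over Siegel sets shows that the complement of the image of $B_L$ in $\Gamma_0\bs G_\infty$ has measure $O(e^{-\kappa L})$. If $x\in B_L$ and $n_\Gamma(\delta x,R)>1$, then $\delta\gamma\delta^{-1}\in\Gamma$ for some $\gamma\ne1$ in $\Gamma_0\cap B_{R+2L}$. Hence
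\begin{equation}\label{thin}
\eta_X(R)\le Ce^{-\kappa L}+\sum_{1\ne\gamma\in\Gamma_0\cap B_{R+2L}}\varphi_\Gamma(\gamma).
\end{equation}

\begin{proof}[Proof of Corollary \ref{conj}]
Let $K_i\subset K_0$. By Lemma \ref{adelic} it suffices to fix $g\in\Xi$ and to prove \eqref{limit} for the subgroups $\Gamma_i=G(\Q)\cap gk_iK_ik_i^{-1}g^{-1}$ of $\Gamma_0=G(\Q)\cap gK_0g^{-1}$, where the $k_i\in K_0$ are arbitrary. These subgroups shrink to $1$ in $G(\Q_p)$, so they are eventually neat. The $\Gamma_0$-conjugacy class of a given $\gamma\ne1$ stays away from $1$ in $G(\Q_p)$. Thus $\varphi_{\Gamma_i}(\gamma)=0$ for large $i$. By \eqref{thin}, Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cong}(1)]
After enlarging $\Gamma_0$ we may assume $\Gamma_0=G(\Z)$ for some linear embedding of $G$. Let $m_p(\gamma)$ be the supremum of the $n$ such that $\Ad(\gamma)\equiv1$ modulo $p^n$ on some non-zero ideal of $\operatorname{Lie}G\otimes\Q_p$, with respect to a fixed lattice. Finis and Lapid \cite[Theorem 5.3 and its corollaries]{FL2} proved that there are $\eps_1,\eps_2>0$ such that every congruence subgroup $\Gamma$ of level $N=\prod p^{n_p}$ satisfies
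\[
\varphi_\Gamma(\gamma)\le C\prod_{p:\ m_p(\gamma)<\eps_1n_p}p^{-\eps_2n_p};
\]
see also \cite[\S5]{ABB}. The product is at most $N^{-\eps_2}\prod_pp^{m_p(\gamma)\eps_2/\eps_1}$.

Write $G=\operatorname{Res}_{F/\Q}G'$ with $G'$ absolutely almost simple. The simple ideals of $\operatorname{Lie}G\otimes\Q_p$ correspond to the places of $F$ above $p$. If $\gamma$ is not central, the matrix of $\Ad(\gamma)-1$ in a fixed $F$-basis has an entry $\xi\ne0$. The denominator of $\xi$ is bounded, and $\prod_pp^{m_p(\gamma)}\le C|N_{F/\Q}(\xi)|\le Ce^{cr(\gamma)}$. A central element $\gamma\ne1$ has finite order, so $\varphi_\Gamma(\gamma)=0$. Since $\vol(X)\le CN^c$, we obtain
\[
\varphi_\Gamma(\gamma)\le Ce^{cr(\gamma)}\vol(X)^{-\eps_3},\qquad\gamma\ne1,
\]
with $\eps_3>0$. By \eqref{thin}, $\eta_X(R)\le C(e^{-\kappa L}+e^{c(R+L)}\vol(X)^{-\eps_3})$. Take for $L$ a large multiple of $R$, and for $R-1$ a small multiple of $\log[\Gamma_0:\Gamma]$. Then Theorem \ref{main} gives the claim.
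\end{proof}

\begin{proof}[Proof of Theorem \ref{cong}(2)]
The groups $\K(N)$ are defined by a faithful rational representation and a $\K_f$-stable lattice. By Lemma \ref{adelic} it suffices to treat $\Gamma=G(\Q)\cap g\K(N)g^{-1}$ for fixed $g$. This group is neat and normal in $\Gamma_0=\Gamma_g$.

For $\gamma\in\Gamma$ the characteristic polynomial of $(\gamma-1)/N$ is integral. So if $\gamma$ is not unipotent, it has an eigenvalue $z$ with $|z-1|\ge N$. As in Lemma \ref{neat}, it follows that $j_\Gamma-j_\Gamma^{\un}$ vanishes on functions supported in $B_{\kappa\log N}$. By \eqref{far} we can fix $b\ge b_0$, independently of $\tau$, such that
\begin{equation}\label{nonunip}
\|j_\Gamma-j_\Gamma^{\un}\|_b^*\le CN^{-d_{\min}-1}.
\end{equation}
Put $\lambda_0=20b^2+1$. By Proposition \ref{holder} with $\vartheta=1$, it remains to show that
\begin{equation}\label{unipbound}
\|j_\Gamma^{\un}-\delta_1\|_b^*\le CN^{-d_{\min}}(\log N)^\ell.
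\end{equation}
The span $\cV$ of $\delta_1$ and all the $j_\Gamma^{\un}$ is finite dimensional by Proposition \ref{finite}. So it is enough to prove this bound for $|j_\Gamma^{\un}(h)-h(1)|$, for each fixed $h$ of compact support. A bound of this kind is proved in \cite[\S3]{FLM}. We include the short argument.

Let $h$ be supported in $B_R$. We claim that if $H=H_{P_*}(x)$ is $G$-reduced, then the number of unipotent $\gamma\ne1$ in $\Gamma$ with $x^{-1}\gamma x\in B_R$ is $O_R(N^{-d_{\min}}e^{2\rho_0(H)})$. The required bound then follows from \eqref{unfold} and Corollary \ref{interp} with $v=v_0+2d_{\min}\log N$.

To prove the claim we may assume that $N$ is large, $P_*=P_0$, and $x=e^H$ with $H$ dominant. The element $\log\gamma$ lies in $N$ times a fixed lattice, and $\Ad(e^{-H})\log\gamma$ is bounded. Hence $\log\gamma\in\uf_0$. Let $m_\alpha$ be the multiplicity of the root $\alpha$, and put $\psi(\alpha)=\min(|\alpha(H)|,\log N)$. The number in question is at most
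\[
C\prod_{\alpha>0}\max\big(1,e^{\alpha(H)}/N\big)^{m_\alpha}=C\exp\Big(2\rho_0(H)-\sum_{\alpha>0}m_\alpha\psi(\alpha)\Big).
\]
It is zero unless the highest root $\beta$ of some irreducible component satisfies $\beta(H)\ge\log N-C$. In that case $\psi(\alpha)+\psi(\alpha+\beta)\ge\log N-C$ for every weight $\alpha$ of $\gf$, including $0$. Choose a rational $Y\ne0$ in $\gf_\beta$, and let $r_\alpha$ be the rank of $\ad Y\colon\gf_\alpha\to\gf_{\alpha+\beta}$. Then $\sum_\alpha r_\alpha\ge2d_{\min}$. For a root $\alpha$, at most one of $\alpha\pm\beta$ is a weight of $\gf$, since $\beta$ has maximal length in its component. So $r_\alpha+r_{\alpha-\beta}\le m_\alpha$. As $\psi(0)=0$, we get
\[
2d_{\min}(\log N-C)\le\sum_\alpha r_\alpha\big(\psi(\alpha)+\psi(\alpha+\beta)\big)\le2\sum_{\alpha>0}m_\alpha\psi(\alpha).
\]
This proves the claim.
\end{proof}

\section{The case of $\SL(n)$}\label{sec-sln}

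We prove Theorem \ref{sln}. Part (1) follows from Theorem \ref{cong}(1), since for $n\ge3$ all subgroups of finite index of $\SL(n,\Z)$ are congruence subgroups \cite{BMS}. For the other two parts put
\[
\mathbf h_t=\sum_p(-1)^pp\,h_t^{\tau,p}.
\]

\begin{proof}[Proof of Theorem \ref{sln}(2)]
Every $k\in\SO(n)$ lies in a maximal torus. So it fixes a subspace of $\pf$ of dimension at least $n-1-\lfloor n/2\rfloor\ge2$. Hence, as in \cite{MS},
\[
\sum_p(-1)^pp\tr\nu_p(k)=\tr\tau(k)\cdot\frac d{dz}\det\big(1-z\Ad(k)|_{\pf}\big)\Big|_{z=1}=0.
\]
Thus $\sum_p(-1)^pp\,\nu_p=0$ in the representation ring of $K_\infty$. For a representation $\nu$ of $K_\infty$, consider the pointwise trace of the heat kernel of $\tau(\Omega)-\Omega$ on $(L^2(G_\infty)\otimes\nu)^{K_\infty}$. It depends only on the class of $\nu$ and is additive in $\nu$. So $\mathbf h_t$ vanishes identically on $G_\infty$. The claim follows, since the regularized trace is linear in the test function.
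\end{proof}

The same proof applies whenever $G_\infty$ is connected and $\rk G_\infty-\rk K_\infty\ge2$.

\begin{proof}[Proof of Theorem \ref{sln}(3)]
Here $d_{\min}=2$. Let $b$, $\lambda_0$ and $\cV$ be as in the proof of Theorem \ref{cong}(2). Since $\lambda_0>20b^2$, Lemmas \ref{heat} and \ref{expansion} show that $\cT$ is a linear form on $\cV$. For $D=j_{\Gamma(N)}-j^{\un}_{\Gamma(N)}$ the first term of \eqref{three} vanishes. So by \eqref{nonunip} and Lemma \ref{heat},
\begin{equation}\label{onlyunip}
\cT(j_{\Gamma(N)})=\cT(j_{\Gamma(N)}^{\un})+O(N^{-3}).
\end{equation}

Let $Q$ be the standard parabolic subgroup of type $(2,1)$. Let $h\in C_c^\infty(\SL(3,\R))$ be invariant under conjugation by $\SO(3)$. The distribution $j^{\un}_{\SL(3,\Z)}$ is proportional to the unipotent contribution for $\GL(3)$ at level one, by the proof of Lemma \ref{adelic}. Arthur's fine expansion \cite[Corollary 8.3]{Ar3} with $S=\{\infty\}$, and the explicit weighted orbital integrals for $\GL(3)$ (\cite{Fl}, \cite[\S14]{MzM1}), give
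\[
j^{\un}_{\SL(3,\Z)}(h)=h(1)+\int_{\uf_Q}h(1+Y)(a\log\|Y\|+a')\,dY+\int_{\uf_0}h(1+Y)w(Y)\,dY.
\]
Here $w(sY)$ is a polynomial in $\log s$ of degree at most two whose coefficients are locally integrable in $Y$. The term with $a'$ includes the minimal class of $\GL(3)$. The term with $\log\|Y\|$ comes only from the trivial class in the Levi subgroups of type $(2,1)$. Its global coefficient is a volume, so $a\ne0$.

The unipotent elements of $\Gamma(N)$ are the matrices $1+NY$ with $Y$ integral and nilpotent. Choose a test function $h^{[N]}$ with $h^{[N]}(1+Y)=h(1+NY)$ for $Y\in\cN$. The unipotent kernels $k_G$ for $(\Gamma(N),h)$ and $(\SL(3,\Z),h^{[N]})$ coincide. Letting $v\to\infty$ in Corollary \ref{interp}, we get
\[
j^{\un}_{\Gamma(N)}(h)=j^{\un}_{\SL(3,\Z)}(h^{[N]})=h(1)+\frac{\mu'(h)-a\mu(h)\log N}{N^2}+O_h\left(\frac{(\log N)^2}{N^3}\right).
\]
Here $\mu(h)=\int_{U_Q(\R)}h(u)\,du$, and $\mu'$ is independent of $N$. We extend $\mu$ and $\mu'$ to all test functions by averaging over $\SO(3)$. Since $\cV$ is finite dimensional, it contains $\mu$ and $\mu'$, and the expansion holds in $\cV$. Applying $\cT$ and using \eqref{onlyunip}, we obtain the stated formula with $A(\tau)=-a\cT(\mu)$ and $B(\tau)=\cT(\mu')$.

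It remains to show that $\cT(\mu)\ne0$. The computation follows that of the $L^2$-torsion in \cite[\S5]{BV} and \cite{MP1}. Let $Q(\R)=MAU$ be the Langlands decomposition, so that $M\cong\SL^\pm(2,\R)$ and $K_M=M\cap K_\infty\cong\mathrm O(2)$. The Plancherel formula for $MA$, applied to the constant term of $\mathbf h_t$ along $Q$, gives
\[
\mu(\mathbf h_t)=\int_{\widehat M}\int_{\af_Q^*}\tr\pi_{\xi,\nu}(\mathbf h_t)\,d\nu\,d\xi,\qquad\pi_{\xi,\nu}=\operatorname{Ind}_{Q(\R)}^{G_\infty}(\xi\otimes e^{i\nu}).
\]
As a $K_M$-module, $\pf\cong\af_Q\oplus\pf_M\oplus\uf_Q$, and $\af_Q$ is a trivial line. Writing $\Lambda^\pm=\sum_p(-1)^p\Lambda^p$, we get $\sum_p(-1)^pp\Lambda^p\pf^*=-\Lambda^\pm\pf_M^*\otimes\Lambda^\pm\uf_Q^*$.

Let $x_1>x_2>x_3$, with $x_1+x_2+x_3=0$, be the infinitesimal character of $\tau$. Since $\tau\not\cong\tau_\theta$, we have $x_2\ne0$. By Kostant's theorem, $\Lambda^\pm\uf_Q^*\otimes V_\tau=\sigma_1-\sigma_2+\sigma_3$, where the $\sigma_i$ are irreducible representations of $M$ of dimensions
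\[
d_1=x_2-x_3,\qquad d_2=x_1-x_3,\qquad d_3=x_1-x_2.
\]
By Kuga's lemma and Frobenius reciprocity,
\[
\tr\pi_{\xi,\nu}(\mathbf h_t)=e^{-t(\tau(\Omega)-\pi_{\xi,\nu}(\Omega))}\sum_i(-1)^i\dim\big(\xi\otimes\Lambda^\pm\pf_M^*\otimes\sigma_i\big)^{K_M}.
\]
For tempered $\xi$ the virtual dimension on the right is $-1$ if $\xi$ is the discrete series representation with the infinitesimal character of $\sigma_i$, and it is $0$ otherwise. The formal degree of this representation is proportional to $d_i$. For it we have $\tau(\Omega)-\pi_{\xi,\nu}(\Omega)=\|\nu\|^2+c_3x_i^2$, where $c_3>0$ depends only on $\mathcal B$. Hence there is $c_4>0$ with
\[
\mu(\mathbf h_t)=c_4\,t^{-1/2}\sum_i(-1)^{i-1}d_i\,e^{-c_3x_i^2t}.
\]
Taking Mellin transforms, we find
\[
\cT(\mu)=-c_4\sqrt{\pi c_3}\,\big(d_1|x_1|-d_2|x_2|+d_3|x_3|\big).
\]
Now $d_1x_1-d_2x_2+d_3x_3=0$. So the expression in parentheses equals $2d_3|x_3|$ if $x_2>0$, and $2d_1x_1$ if $x_2<0$. In both cases it is positive, and $A(\tau)\ne0$.
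\end{proof}

\begin{thebibliography}{MzM3}
\bibitem[ABB]{ABB} M. Abert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. 185 (2017).
\bibitem[Ar1]{Ar1} J. Arthur, \emph{A trace formula for reductive groups I}, Duke Math. J. 45 (1978).
\bibitem[Ar2]{Ar2} J. Arthur, \emph{The trace formula in invariant form}, Ann. of Math. 114 (1981).
\bibitem[Ar3]{Ar3} J. Arthur, \emph{A measure on the unipotent variety}, Canad. J. Math. 37 (1985).
\bibitem[Ar4]{Ar4} J. Arthur, \emph{An introduction to the trace formula}, Clay Math. Proc. 4 (2005).
\bibitem[BMS]{BMS} H. Bass, J. Milnor, J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).
\bibitem[BV]{BV} N. Bergeron, A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).
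\bibitem[Be1]{Be1} T. Berland, \emph{Asymptotics of analytic torsion for congruence quotients of $\SL(n,\R)/\SO(n)$}, arXiv:2507.10339.
\bibitem[Be2]{Be2} T. Berland, \emph{Asymptotic behaviour of analytic torsion and cohomological torsion for $\Q$-rank $1$ arithmetic groups}, arXiv:2604.22711.
\bibitem[BGV]{BGV} N. Berline, E. Getzler, M. Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.
\bibitem[Bo]{Bo} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.
\bibitem[CGT]{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).
\bibitem[FL1]{FL1} T. Finis, E. Lapid, \emph{On the continuity of the geometric side of the trace formula}, Acta Math. Vietnam. 41 (2016).
\bibitem[FL2]{FL2} T. Finis, E. Lapid, \emph{An approximation principle for congruence subgroups}, J. Eur. Math. Soc. 20 (2018).
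\bibitem[FL3]{FL3} T. Finis, E. Lapid, \emph{An approximation principle for congruence subgroups II: application to the limit multiplicity problem}, Math. Z. 289 (2018).
\bibitem[FLM]{FLM} T. Finis, E. Lapid, W. M\"uller, \emph{Limit multiplicities for principal congruence subgroups of $\GL(n)$ and $\SL(n)$}, J. Inst. Math. Jussieu 14 (2015).
\bibitem[Fl]{Fl} Y. Flicker, \emph{The trace formula and base change for $\GL(3)$}, Lecture Notes in Math. 927, Springer, 1982.
\bibitem[MzM1]{MzM1} J. Matz, W. M\"uller, \emph{Analytic torsion of arithmetic quotients of the symmetric space $\SL(n,\R)/\SO(n)$}, Geom. Funct. Anal. 27 (2017); arXiv:1607.04676.
\bibitem[MzM2]{MzM2} J. Matz, W. M\"uller, \emph{Approximation of $L^2$-analytic torsion for arithmetic quotients of the symmetric space $\SL(n,\R)/\SO(n)$}, J. Inst. Math. Jussieu 19 (2020); arXiv:1709.07764.
\bibitem[MzM3]{MzM3} J. Matz, W. M\"uller, \emph{Analytic torsion for arithmetic locally symmetric manifolds and approximation of $L^2$-torsion}, J. Funct. Anal. 284 (2023); arXiv:2002.04598.
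\bibitem[MS]{MS} H. Moscovici, R. Stanton, \emph{R-torsion and zeta functions for locally symmetric manifolds}, Invent. Math. 105 (1991).
\bibitem[MP1]{MP1} W. M\"uller, J. Pfaff, \emph{Analytic torsion and $L^2$-torsion of compact locally symmetric manifolds}, J. Differential Geom. 95 (2013).
\bibitem[MP2]{MP2} W. M\"uller, J. Pfaff, \emph{The analytic torsion and its asymptotic behaviour for sequences of hyperbolic manifolds of finite volume}, J. Funct. Anal. 267 (2014).
\bibitem[Ra]{Ra} J. Raimbault, \emph{Asymptotics of analytic torsion for hyperbolic three-manifolds}, Comment. Math. Helv. 94 (2019).
\end{thebibliography}

\end{document}
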